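# Streaming Pattern Matching with k Edits in Almost Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve streaming pattern matching with $k$ edits in $k^{1+o(1)}\operatorname{polylog} n$ space and amortized time per symbol. The best previous bounds were $\tilde O(k^2)$, and $\Omega(k)$ space is necessary. We also give exact edit distance sketches of size $k^{1+o(1)}\operatorname{polylog} n$ that are built in one pass in that much space. Both results rest on a new embedding theorem: edit distance capped at $k$, on strings of any length, embeds into $\ell_1$ with distortion $2^{O(\sqrt{\log k\log\log k})}$. This distortion is optimal up to the constant in the exponent.

## 1. Introduction

A pattern $P$ and then a text $T$ arrive one symbol at a time. After each text symbol we must output the least edit distance between $P$ and a suffix of the text read so far, or report that it exceeds $k$. All memory is counted. Let $n=|P|+|T|$, let the alphabet have size $n^{O(1)}$, and let $\tilde O$ hide factors $(\log n)^{O(1)}$.

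For Hamming distance, $\tilde O(k)$ space suffices [CKP]. Kociumaka, Porat and Starikovskaya [KPS] asked whether edit distance is on a par with Hamming distance.

### Previous results

**Streaming.** The algorithm of [KPS] uses $\tilde O(k^5)$ space and $\tilde O(k^8)$ amortized time per symbol. Bhattacharya and Koucký [BK2] improved both bounds to $\tilde O(k^2)$ and asked for subquadratic space.

**Sketches.** Sketches that determine edit distances up to $k$ were given with size $\tilde O(k^8)$ [BZ], $\tilde O(k^3)$ [JNW] and $\tilde O(k^2)$ [KPS, BK1]. Koucký and Saks [KS] obtained size $k\,2^{O(\sqrt{\log n\log\log n})}$, but gave no small-space encoder or decoder. Kociumaka, Nogler and Wellnitz [KNW1, KNW2] name this as an obstacle to streaming pattern matching in almost linear space.

**Embeddings.** Ostrovsky and Rabani [OR] embed edit distance into $\ell_1$ with distortion $2^{O(\sqrt{\log n\log\log n})}$, and a recent preprint [O] proves a matching lower bound. The best guarantee independent of $n$ separates distance $k$ from distance $\Theta(k^2)$ [CGK].

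### New results

Write $\Gamma=2^{\sqrt{\log k\log\log k}}=k^{o(1)}$, and let $\hat O(f)$ denote $f\cdot\Gamma^{O(1)}(\log n)^{O(1)}$.

**Theorem 1.** Streaming pattern matching with $k$ edits can be solved in $\hat O(k)$ bits of space and $\hat O(nk)$ total time, including the processing of the pattern. With probability at least $1-1/n$, all answers are correct.

The space bound is optimal up to the factors hidden in $\hat O$. Take $P=(1,\beta_1)\cdots(k,\beta_k)$ for bits $\beta_i$. The answer for the one-symbol text $(i,1)$ reveals $\beta_i$, so the Index lower bound gives $\Omega(k)$ bits. As noted in [BK2], time $\tilde O(k^{1-\varepsilon})$ per symbol for all $k$ would refute the Strong Exponential Time Hypothesis [BI].

**Theorem 2.** Strings of length at most $n$ have randomized sketches of $\hat O(k)$ bits, computable in one pass in $\hat O(k)$ space and $\hat O(nk)$ time. Given the sketches of $x$ and $y$, a decoder using $\hat O(k)$ space and $\hat O(k^2)$ time outputs an optimal edit script if $\mathrm{ed}(x,y)\le k$, and otherwise reports $\mathrm{ed}(x,y)>k$. It errs with probability at most $1/n$.

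Compared with [KS], the construction is streaming, and the superpolylogarithmic overhead depends on $k$ instead of $n$.

**Theorem 3.** There is $\gamma=\Gamma^{O(1)}$, independent of $n$, with the following property. For every power of two $t\le k$, there is a random function $h_t$ from strings of length at most $n$ to $O(\log n)$ bits such that

1. $\Pr[h_t(x)\ne h_t(y)]\le\gamma\,\mathrm{ed}(x,y)/t$;
2. $\Pr[h_t(x)=h_t(y)]\le k^{-4}$ whenever $\mathrm{ed}(x,y)\ge t$.

Its seed has $\hat O(1)$ bits. Given random access to $x$, the value $h_t(x)$ is computable in $\hat O(k)$ space and $\hat O(k(|x|+1))$ time.

**Corollary 4.** For every $n$, the metric $\min(\mathrm{ed},k)$ on strings of length at most $n$ embeds into $\ell_1$ with distortion $\Gamma^{O(1)}$. Public-coin sketches of $O(1)$ bits distinguish distance at most $d$ from distance at least $d^{1+o(1)}$.

*Proof.* The $\ell_1$ metric $\sum_t t\Pr[h_t(x)\ne h_t(y)]$ lies between $\min(\mathrm{ed},k)/4$ and $O(\gamma\log k)\min(\mathrm{ed},k)$. For the second claim, choose $t=k\ge 10\gamma d$ and hash $h_t$ to $O(1)$ bits. ∎

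By [O], distortion $\Gamma^{\Omega(1)}$ is necessary already for strings of length at most $k$.

### Approach

The main new step is in Section 3. We cut a string into pieces that are periodic except in a few places, and shrink each piece to length $\operatorname{poly}(k)$ by resizing its periodic stretches. Such kernels are known when both strings are available [D+]. Here each string must be shrunk on its own, and one edit in a long periodic stretch creates a new irregularity that needs room in the kernel. We allocate this room by a history-independent labeling, weighted by the cost of repairing each irregularity.

Sections 4 and 5 use Theorem 3 to turn edits into mismatches from which an optimal script can be decoded. This step builds on the decompositions of [BK1] and the watermarking of [KS]. Section 6 feeds the result to a streaming $k$-mismatch algorithm, following the plan of [BK2].

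## 2. Tools

We may assume that $k$ is a sufficiently large power of two and that $k\le n$. Fix a power of two $b\in[\Gamma,2\Gamma)$. If $J=O(\log k/\log b)$, then $(\log k)^{O(J)}=\Gamma^{O(1)}$.

Strings are indexed from 0, and $x[i,j)$ denotes a substring. A probability is *negligible* if it can be made $n^{-c}$ for any constant $c$. By the triangle inequality, upper bounds linear in $\mathrm{ed}(x,y)$ need only be proved for a single edit. (Perform deletions first, so that lengths stay at most $n$.)

**(T1) Periods.** Call a string *smooth* if it has a period at most $k$. By the Fine–Wilf theorem, a smooth string has the same least period as each of its substrings of length at least $2k$. So if two smooth substrings overlap in at least $2k$ positions, their union is smooth.

**(T2) Hashing.** Karp–Rabin (KR) fingerprints have $O(\log n)$ bits, and we disregard their negligible collision probability. Strings used as hash keys are first replaced by their fingerprints. We use three standard facts.

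- If pairwise independent events have total probability $\mu$, one of them occurs with probability at least $\mu/(1+\mu)$.
- If they are $r$-wise independent and $\mu\ge Cr$ for a large constant $C$, none occurs with probability $2^{-\Omega(r)}$ [SSS].
- The *min-hash* of a set is its element of least value under an $O(1)$-wise independent hash function. Nonempty sets $A,B$ have different min-hashes with probability $O(|A\triangle B|/|A|)$ [I]. For multisets, number the copies of each element.

**(T3) Compressed storage** [KPS, Section 4]. Let $\mathrm{lz}(x)$ be the number of LZ77 phrases of $x$. One can store $x$ in $\tilde O(\mathrm{lz}(x))$ space with $\tilde O(1)$-time random access and longest common extension (LCE) queries. Stored strings $x,y$ can be concatenated in $\tilde O(\mathrm{lz}(xy))$ time. The store can be built from a run-length grammar of size $g$ in $\tilde O(g)$ time.

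**(T4) Landau–Vishkin** [LV]. With $O(t^2)$ LCE queries and $O(t)$ words, one computes the furthest entry of each cost up to $t$, one cost at a time, on $O(t)$ consecutive diagonals of an edit distance table. This also applies to the pattern matching table, where the start in the text is free. Tracing back by recursive halving over the costs gives an optimal script with $\tilde O(t^2)$ queries and $\tilde O(t)$ space.

**(T5) Streaming mismatches** [CKP], in the form stated in [BK2]. For a streamed pattern and text, the occurrences with at most $\kappa$ mismatches can be reported online in $\tilde O(\kappa)$ space and $\tilde O(\sqrt\kappa)$ time per symbol, with negligible error. The positions and symbols of the mismatches are available on demand in $O(\kappa)$ time.

**(T6) Nisan's generator** [N]. A read-once branching program of width $n^{O(1)}$ that reads $n$ blocks of $\tilde O(1)$ random bits can be fooled, with negligible error, using a seed of $\tilde O(1)$ bits. Each block is computable in $\tilde O(1)$ time.

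## 3. A fingerprint whose distortion does not depend on length

### 3.1 Short strings

The following is a small-space version of the recursion of [OR].

**Lemma 5.** Theorem 3 holds for strings of length at most $k^{15}$.

*Proof.* Pad strings with infinitely many blanks, and let $J$ be least with $b^J\ge k^{15}$. For $j\le J$ and powers of two $s\le\min(k,b^j)$, we define a random function $f_{j,s}(X)$ that depends only on $X[0,2b^j)$ and has two properties:

- One edit changes its value with probability at most $a_j/s$.
- If $\mathrm{ed}(X[0,b^j),Y[0,b^j))\ge s$, the values on $X$ and $Y$ agree with probability at most $k^{-4}$.

Set $f_{0,1}(X)=X[0]$ and $a_0=1$. For $j\ge1$, the value is the KR fingerprint of the outputs of $O(\log k)$ independent trials. A trial considers each offset $g\in\{0,b^{j-1},\dots,(b-1)b^{j-1}\}$ and each power of two $\sigma\le\min(s,b^{j-1})$. Independently with probability $\sigma/s$, it selects $(g,\sigma)$ and outputs the min-hash of the multiset
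$$\{\,f_{j-1,\lceil\sigma/2\rceil}(X[g+\delta,\infty)) : 0\le\delta<\lceil\sigma/8\rceil\,\}.$$
Each trial has its own copy of the inner function for each $\sigma$.

*Far strings.* Let $d_g$ be the distance between the length-$b^{j-1}$ substrings of $X$ and $Y$ at offset $g$. If $d_g\geq1$, let $\sigma_g$ be the largest power of two at most $\min(s,d_g)$. Since $\sum d_g\ge s$, we have $\sum\sigma_g\ge s/2$. So some $(g,\sigma_g)$ is selected with probability at least $1-e^{-1/2}$.

Shifting the two substrings by $\delta,\delta'<\lceil\sigma_g/8\rceil$ leaves them at distance at least $\sigma_g-2\delta-2\delta'\ge\lceil\sigma_g/2\rceil$. By induction, the two multisets are disjoint with probability at least $1-k^{-2}$. Each trial therefore separates $X$ from $Y$ with probability at least $1/3$, which suffices.

*One edit.* Suppose the edit is at position $e$, and fix a selected pair $(g,\sigma)$.

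- If $g+3b^{j-1}\le e$, nothing changes.
- If $g>e$, the suffixes shift by at most one position. The multisets differ in at most two elements, so the min-hash changes with probability $O(1/\sigma)$.
- At most three offsets remain. For these, corresponding suffixes differ by at most one edit, so the min-hash changes with probability $O(a_{j-1}/\sigma)$.

Multiplying by $\sigma/s$ and summing gives $a_j=O(\log^2k)(a_{j-1}+b)$. Hence $a_J=\Gamma^{O(1)}$. Deleting blanks cannot increase edit distance, so $f_{J,t}$ has properties 1 and 2.

*Evaluation.* Evaluate a function on $\ell$ consecutive suffixes at once. For each selected $(g,\sigma)$, evaluate the inner function on $\ell+\lceil\sigma/8\rceil-1$ consecutive suffixes, slide the multiset along them, and update $\ell$ running KR fingerprints. Throughout, $\ell=O(Jk)$.

There are $\Gamma^{O(1)}$ functions in all. Precompute their values on the blank string, and skip calls that start in the padding. On input $x$, at most $(|x|+1)\Gamma^{O(1)}$ calls remain. Each takes $\hat O(k)$ time apart from recursion, and the recursion stack takes $\hat O(k)$ space. ∎

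### 3.2 Cutting into nearly periodic pieces

Call position $i$ of $x$ *rough* if $i+3k\le|x|$ and $x[i,i+3k)$ is not smooth. By (T1):

> (∗) Every maximal interval of rough positions, except possibly the first and last, has length at least $k$.

Let $N=Ck^2\log k$ for a large constant $C$. We cut $x$ into *pieces* from left to right. The $j$th piece uses the $j$th of a sequence of $O(\log k)$-wise independent hash functions with $k^2$ values. If the piece starts at $c$, call a rough position $i>c$ *chosen* when the key
$$\big(\lfloor(i-c)/k\rfloor,\ x[i,i+3k)\big)$$
hashes to zero. The next piece starts at the first chosen position or at the $N$th rough position after $c$, whichever comes first. If neither exists, the current piece is the last.

Distinct rough positions have distinct keys, because equal windows less than $k$ apart are smooth. Each piece, viewed as a string, has at most $N$ rough positions. By (∗), they form $O(k\log k)$ intervals.

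**Lemma 6.** If $\mathrm{ed}(x,y)=1$, then with probability $1-O(\log^2k/k)$ the two sequences of pieces are identical except for one pair of pieces at distance 1. A seed of $\tilde O(1)$ bits suffices.

*Proof.* First let the hash functions be independent. Write $x=uav$ and $y=ua'v$ with $|a|,|a'|\le1$, and put $e=|u|$. Call a position of $x$ *early* if it is at most $e-3k$, *late* if it exceeds $e+|a|$, and *near* otherwise. Do the same in $y$, using $a'$. Late positions of $x$ and $y$ correspond, and have the same windows.

The two processes agree while their cuts are early. The first piece not ended by an early cut is *critical*. For a piece with common start $c$, consider three bad events, each in either string.

1. A near position is chosen. This has probability $O(1/k)$.
2. Among the first $N$ late rough positions, one whose key differs between $x$ and $y$ is chosen. Such positions lie in one residue class modulo $k$, so by (∗) there are $O(N/k)$ of them. The probability is $O(\log k/k)$.
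3. There are at least $N$ rough positions after $c$, and none of the first $N$ is chosen. By (T2), this has probability $O(1/k)$.

If the critical piece avoids these events, it ends at corresponding late positions or at the ends of both strings. All later pieces then agree.

Call a piece, up to and including the critical one, a *candidate* if fewer than $N$ early rough positions follow its start. The critical piece is a candidate. Given the past, a candidate has none of its first $k^2/2$ rough positions chosen with probability at least $1/2$. In that case it either is critical or consumes $k^2/2$ early rough positions. So the expected number of candidates is $O(N/k^2)=O(\log k)$. Each uses a fresh hash function, which gives the claimed bound.

Finally, the conclusion of the lemma is tested by a read-once branching program over the hash functions. Its state consists of the two current cut positions and $O(1)$ bits. Apply (T6). ∎

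### 3.3 Shrinking a piece

Put $G=k^3$ and $\Lambda=k^6$. Choose $o$ uniformly in $[0,\Lambda)$ and define grid points $g_i=i\Lambda-o$ for $i\in\mathbb Z$. A piece $z$ is *clean* if every grid point is more than $3G$ away from $0$, from $|z|$, and from all rough positions of $z$. A given piece is unclean with probability $O(Gk\log k/\Lambda)\le1/k$.

Let $z$ be clean. The grid points $g_1,\dots,g_r$ inside $z$ split it into *cells* $z_0,\dots,z_r$. By (T1), $z[g_i-3G,g_i+3G)$ is smooth for $1\le i\le r$. The *core* of a cell is what remains after removing the $G$ symbols next to each of these grid points.

**Weights.** Set $\omega_0=\omega_r=k$. For $0<i<r$, let $\omega_i$ be the edit distance from $z_i$ to the nearest smooth string, capped at $k$. Call a cell *positive* if $\omega_i>0$. A positive interior cell contains a rough position, and each rough interval lies in one cell. So there are $O(k\log k)$ positive cells, and the total weight is at most $k^3$.

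**Lemma 7.**

(a) If $\omega_i<k$, then $\omega_i$ edits inside the core of cell $i$ make $z[g_i-G,g_{i+1}+G)$ smooth. We call this *repairing* the cell.

(b) If $z,z'$ are clean and $\mathrm{ed}(z,z')=1$, their weight vectors differ in at most one coordinate, by at most 2.

*Proof.* (a) Align $z_i$ optimally with a nearest smooth string $v$. There are fewer than $k$ edits, so some $2k$ consecutive symbols of $z_i[G,2G)$ are matched to consecutive symbols of $v$. Replace the part of $v$ before them by the part of $z_i$ before them. By (T1) the result is smooth, and the cost does not increase. Do the same at the right end. The first and last $G$ symbols of the cell are now untouched, and (T1) gives the claim.

(b) Cleanness implies that the numbers of cells agree. Cells before the edit are equal. The cell containing the edit changes by at most two edits. A later interior cell is shifted by at most one position. By (a), a repair of it in either string also makes its counterpart smooth, so its weight is unchanged. ∎

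**Slots.** We arrange the positive cells in a random binary search tree, in the spirit of the history-independent arrays of [B+]. Cell $i$ owns the *units* $(i,1),\dots,(i,\omega_i)$. Given a range of cells of total weight $W>0$, order its units lexicographically. Take the min-hash of the units with rank in $(W/4,\lceil3W/4\rceil]$, make its owner the root, and recurse on both sides. Use an independent hash function at each depth.

Each side has weight less than $3W/4$. So all depths, counted from 0, are less than $H=8\log k$.

For a cell $i$ at depth $d$, let $l$ be its nearest ancestor with $l<i$. If there is none, put $l=-1$ and $\lambda(-1)=-1$. The *slot* of $i$ is
$$\lambda(i)=\lambda(l)+\min(i-l,\ 2^{H-d}).$$
Summing this recurrence, every $j$ in the subtree of $i$ satisfies
$$0<\lambda(j)-\lambda(l)\le j-l\qquad\text{and}\qquad\lambda(j)-\lambda(l)<2^{H-d+1}.$$
Applied to the two children of $i$, these bounds show that $\lambda$ is strictly increasing. They also give $0\le\lambda(i)\le\min(i,2k^8)$. Define
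$$F(z)=\{(i,\lambda(i),u):1\le u\le\omega_i\},\qquad \Delta(z,z')=|F(z)\triangle F(z')|.$$

**Lemma 8.** If $z,z'$ are clean and $\mathrm{ed}(z,z')=1$, then $\mathbb E\,\Delta(z,z')=O(\log k)$, where the expectation is over the tree's hash functions.

*Proof.* By Lemma 7(b), it suffices to consider adding one unit. Follow the recursion towards its cell for as long as the roots agree. All subtrees off this path receive identical slots.

Consider a range on the path, with weights $W$ and $W+1$. If $W=0$, it contributes one element to $\Delta$. Otherwise the two sets of eligible units have size at least $W/2$ and differ in $O(1)$ units. The roots then differ with probability $O(1/W)$, and in that case at most $2W+1$ elements of $F$ are affected. So each of the $H$ depths contributes $O(1)$ in expectation. ∎

**The kernel.** Let $i<j$ be consecutive positive cells. The *gap* $z[g_{i+1}-G,g_j+G)$ between their cores is smooth by (T1). Let $q$ be its least period, and put
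$$\varphi_q(i)=q\left\lfloor(\lambda(i)-i)\Lambda/q\right\rfloor .$$
Change the length of the gap by $\varphi_q(j)-\varphi_q(i)$, by inserting or deleting whole periods. Its new length is within $k$ of $(\lambda(j)-\lambda(i)-1)\Lambda+2G$, and so is at least $G$.

The *kernel* $K(z)$ is the result of resizing all gaps in this way. The total change in length is $(\lambda(r)-r)\Lambda$, up to an error of $k$ per gap. Hence
$$|K(z)|\le\min(2|z|,\ k^{15}).$$

**Lemma 9.** Write $\mathrm{ed}_k=\min(\mathrm{ed},k)$. For all clean $z,z'$ and every choice of the tree's hash functions,
$$\big|\mathrm{ed}_k(K(z),K(z'))-\mathrm{ed}_k(z,z')\big|\le2\Delta(z,z').$$

*Proof.* We start with a pumping claim. Let $X=AUB$ and $Y=A'U'B'$, where $\big||A|-|A'|\big|<k$ and $U,U'$ are smooth of length at least $G$.

> If $\mathrm{ed}(X,Y)<k$, then $U$ and $U'$ have the same least period $q$. Moreover, lengthening both, or shortening both, by one period does not increase the distance.

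Indeed, an optimal alignment matches some $2k$ consecutive symbols of $U[2k,G-2k)$ to consecutive symbols, and these lie in $U'$. By (T1), the least periods agree. Now duplicate or delete $q$ of these matched symbols in both strings.

Write $\Delta=\Delta(z,z')$. We may assume $\Delta<k$. Call a cell *shared* if it is positive and has the same slot in both strings. The weights of the unshared cells, over both strings, sum to at most $\Delta$. The end cells have weight $k$, so they are shared. In particular, both strings have the same number of cells.

Repair all unshared positive cells, obtaining $\tilde z$ and $\tilde z'$. Their cores also occur in the kernels. Make the same edits there, obtaining $\tilde K$ and $\tilde K'$. Each of these two steps uses at most $\Delta$ edits in total. So it suffices to prove
$$\mathrm{ed}_k(\tilde z,\tilde z')=\mathrm{ed}_k(\tilde K,\tilde K').\tag{1}$$

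A repair merges a core and its two adjacent gaps into one smooth gap. By (T1), the merged gaps have the same least period. Thus between consecutive shared cells $i<j$, the string $\tilde z$ has a single smooth gap, with some least period $q$. The length changes telescope, so in $\tilde K$ this gap is resized by exactly $\varphi_q(j)-\varphi_q(i)$.

The same holds for $\tilde z'$ and $\tilde K'$, with the same slots and some period $q'$. Corresponding gaps of $\tilde z$ and $\tilde z'$ start at most $\Delta<k$ positions apart.

Suppose $\mathrm{ed}(\tilde z,\tilde z')<k$, and process the gaps from left to right. At each gap the claim gives $q=q'$, so the two strings require the same resizing. Performing it one period at a time does not increase the distance, and it preserves the relative offsets of later gaps. Hence $\mathrm{ed}(\tilde K,\tilde K')\le\mathrm{ed}(\tilde z,\tilde z')$.

If $\mathrm{ed}(\tilde K,\tilde K')<k$, undoing the resizings from left to right gives the opposite inequality in the same way. Together these prove (1). ∎

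### 3.4 Proof of Theorem 3

Let $f_s$ be the function of Lemma 5 with threshold $s$. One trial cuts $x$ into pieces $z^1,z^2,\dots$ and uses the same grid and tree hashes for all of them. It lists:

- the number of pieces, and $(i,\mathrm{KR}(z^i))$ for each unclean piece;
- each pair $(i,u)$ with $z^i$ clean and $u\in F(z^i)$, sampled with probability $1/t$;
- each triple $(i,s,f_s(K(z^i)))$ with $z^i$ clean and $s\le t$ a power of two, where $(i,s)$ is sampled with probability $s/t$.

Sampling uses pairwise independent hashing. The value $h_t(x)$ is the KR fingerprint of the lists from $O(\log k)$ independent trials.

*Property 1.* Consider one edit and one trial. Except with probability $O(\log^2k/k)$, exactly one pair of pieces $z,z'$ differs, it is at distance 1, and both pieces are clean. The sampled pairs then differ with probability at most $\mathbb E\Delta/t$.

By Lemma 9, $\mathrm{ed}_k(K(z),K(z'))\le1+2\Delta$. By Lemma 5, the triples therefore differ with probability at most $\Gamma^{O(1)}(1+2\mathbb E\Delta)/t$. (When the kernels are at distance at least $k\geq t$, the conditional bound is trivial.) Lemma 8 and a union bound over the trials finish the proof.

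*Property 2.* Fix the cuts, grid and trees. The lists differ if the numbers of pieces differ, or if some unequal pair includes an unclean piece. Otherwise, for each unequal pair $i$, let $\Delta_i$ be its value of $\Delta$, and let $d_i$ be the distance between its kernels, capped at $t$.

The distances between corresponding pieces sum to at least $t$. So Lemma 9 gives $\sum_i(d_i+2\Delta_i)\ge t$. There are two cases.

- If $\sum\Delta_i\ge t/4$, the sampled pairs differ with probability at least $1/5$, by (T2).
- Otherwise $\sum d_i>t/2$. Round each nonzero $d_i$ down to a power of two $s_i$, so that $\sum s_i\ge t/4$. Some $(i,s_i)$ is sampled with probability at least $1/5$, and its triple then differs with probability at least $1-k^{-4}$.

Each trial thus separates $x$ from $y$ with probability at least $1/6$, which suffices.

*Resources.* Testing and hashing one position takes $\tilde O(k)$ time. By Lemma 7(a), an interior weight $\omega_i$ is the capped distance from $z_i$ to the nearest prefix of the periodic extension of its first $2k$ symbols. Banded dynamic programming computes it in $O(k|z_i|)$ time and $O(k)$ words.

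A piece $z$ has at most $k(|z|+1)$ units. We enumerate them without storing them. We store the kernel as $O(k\log k)$ pointers, periods and lengths, which gives random access to it. Since $|K(z)|\le2|z|$, Lemma 5 gives the claimed time and space. ∎

## 4. Blocks, records and tables

### 4.1 Blocks

We need a second decomposition, which is online and does not depend on positions. It plays the role of the decomposition in [BK1].

Fix $t\le k^2$. Let $L=\lfloor\log n\rfloor+1$, and let $p$ be the largest power of two at most $1/(200tL)$. For each power of two $\tau\le n$, *mark* each string of length $\tau$ with probability $p/\tau$, using $O(\log n)$-wise independent hashing.

Scan the input and end the current block as soon as it has a marked suffix. The last block, which may be empty, is the *tail*. We call the resulting blocks *$t$-blocks*.

**Lemma 10.**

(a) The expected number of cuts in $x$ is at most $|x|/(100t)$.

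(b) Except with negligible probability, every block $B$ has $\mathrm{lz}(B)=O(t\log^2n)$. The current block can be maintained in the store (T3) in $\tilde O(t)$ space and $\tilde O(t)$ time per symbol.

(c) Let $y=T[a,e)$ and $d=\mathrm{ed}(x,y)$. With probability at least $1-(d+1)/(100t)$, the cuts of $x$ and the cuts of $T$ in $(a,e]$ split $x$ and $y$ into equally many parts, and the distances between corresponding parts sum to $d$.

*Proof.* (a) A marked string ends at a given position with probability at most $2p$.

(b) We use a counting argument of [RRRS]. Let $v$ be a substring of the input, and let $d_\tau$ be its number of distinct substrings of length $\tau$. Assign to each LZ77 phrase of $v$, of length $\ell$, the power of two $\tau\in[2\ell,4\ell)$.

Apart from $O(1)$ phrases per $\tau$ near the ends of $v$, a phrase together with its next symbol lies in at least $\tau/2$ windows of length $\tau$. These windows are leftmost occurrences in $v$, so their contents are distinct. Each contains at most three phrases assigned to $\tau$. Hence
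$$\sum_\tau d_\tau/\tau\ge(\mathrm{lz}(v)-O(\log n))/6.$$
By (T2) and a union bound, every substring $v$ with $\mathrm{lz}(v)\ge Ct\log^2n$ contains a marked string. A block without its last symbol contains none, which proves the size bound.

To find the cuts, append each symbol using (T3), and keep a rolling KR fingerprint for each $\tau$. Abort if the size bound fails.

(c) An optimal alignment consists of $d$ edits and the exactly matched segments between them. Consider the windows of power-of-two length in $x$, and those in $T$ whose last symbol lies in $y$. Call such a window *bad* if it is not contained in one matched segment. At most $(2d+1)\tau$ windows of length $\tau$ are bad. So with probability at least $1-(2d+1)pL$, no bad window is marked.

The alignment then gives a bijection between the marked windows under consideration, preserving the order of their symbols. None of those in $T$ starts before $a$, so earlier cuts of $T$ have no effect. Both scans repeatedly take the earliest-ending marked window that lies after the previous cut. Their cuts therefore correspond and lie on the alignment. ∎

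### 4.2 Records

The next lemma uses the recompression technique of [J]. A similar grammar is used in [BK1, KS].

**Lemma 11.** There is a random map from strings $x$ to sets $R(x)$ of $O(\log n)$-bit records such that
$$|R(x)|=O(1+\mathrm{lz}(x)\log^2n),\qquad |R(x)\triangle R(y)|=O(\mathrm{ed}(x,y)\log^2n).$$
It is computable in one pass in $\tilde O(|R(x)|)$ space and $\tilde O(|x|+1)$ time. Except with negligible probability, $R(x)$ is a run-length grammar for $x$.

*Proof.* Perform $O(\log n)$ rounds, each of which partitions the current string into groups. In odd rounds, the groups are the maximal runs of one symbol. In even rounds, hash the symbols to pairwise independent bits, group each adjacent pair with bits $0,1$, and leave the other symbols as singletons.

Describe a group by its pair of symbols, or by a symbol and a multiplicity. Replace it by an $O(\log n)$-bit hash of this description, and record the round, the hash and the description. Use fresh hash functions in each round. Finally, record the first symbol of the last string as the root, with a special value for the empty string.

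Barring collisions, every two rounds reduce the expectation of (length $-\,1$) by a factor $3/4$. So only the root remains, except with negligible probability. The rounds can run as a pipeline, which gives the resource bounds.

Whether two adjacent symbols are separated by a group boundary depends only on those two symbols. This has two consequences.

*Edits.* If the current strings are $AuB$ and $AvB$, they share all groups except those meeting $u$, $v$, the last symbol of $A$, or the first symbol of $B$. So the differing middle parts grow by at most two symbols per round. One edit therefore changes $O(\log^2n)$ records.

*Size.* Suppose the current string is partitioned into single symbols and at most $\mathrm{lz}(x)$ phrases that occur earlier. Groups inside a phrase that avoid its first and last symbols also occur as groups in the earlier occurrence. They create no new records, and they form a phrase in the next round. Treat all other groups as single symbols. Their number grows by at most $2\,\mathrm{lz}(x)$ per round, which gives the size bound. ∎

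### 4.3 Tables

The following is a standard invertible hash table (compare [GM]). Write $\mathrm{Ham}$ for Hamming distance.

**Lemma 12.** Let $s\geq 2$ and $w=\tilde O(1)$. There is a random map $Z$ from polynomial-size sets $S\subseteq[1,2^w)$ to vectors of $O(s\log s)$ integers of $w+O(\log n)$ bits, with
$$\mathrm{Ham}(Z(S),Z(S'))=O(|S\triangle S'|\log s).$$
Given the $D$ nonzero entries of $Z(S)-Z(S')$, a decoder running in $\tilde O(D+1)$ time either fails or returns $S\setminus S'$ and $S'\setminus S$. It returns at most $D$ items, and it is wrong with negligible probability. If $|S\triangle S'|\le s$, it fails with probability at most $0.01$.

*Proof.* Use $\lceil\log(200s)\rceil$ independent rows, each hashing the items pairwise independently to $2s$ buckets. Fix a prime $Q>2^wn^c$ and a random $\xi\in\mathbb F_Q$. A bucket stores the sum of its items $v$, and the sum of $\xi^v$ modulo $Q$.

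From a bucket difference $(v,\phi)$, accept the item $|v|$ with sign $\operatorname{sgn}(v)$ if $0<|v|<2^w$ and $\phi\equiv\operatorname{sgn}(v)\xi^{|v|}$. Then check that the signed sum of $\xi^{|v|}$ over the distinct accepted items equals the sum of $\phi$ over the first row. Fail if it does not.

A test passes wrongly only if $\xi$ is a root of a nonzero polynomial of degree less than $2^w$. If $|S\triangle S'|\le s$, each differing item is isolated in each row with probability at least $1/2$. A union bound finishes the proof. ∎

## 5. From edits to mismatches

From now on assume $k\ge\log n$. Raising $k$ to this value costs only polylogarithmic factors.

**Proposition 13.** There is a random map $E$ from strings of length at most $n$ to vectors of $M=\hat O(k)$ integers of $\tilde O(1)$ bits, with a seed of $\hat O(1)$ bits, such that:

(a) $\mathbb E\,\mathrm{Ham}(E(x),E(y))\le\hat O(1)\cdot\mathrm{ed}(x,y)$.

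(b) Given $E(x)-E(y)$, a decoder returns an edit script or fails. On the zero vector it returns the empty script. It returns a script that does not transform $x$ into $y$ only with negligible probability. If $\mathrm{ed}(x,y)\le k$, it returns an optimal script with probability at least $1-k^{-3}$.

(c) Except with negligible probability, $E(x)$ is computed in one pass in $\hat O(k)$ space and $\hat O(k(|x|+1))$ time. The decoder uses $\hat O(k)$ space and $\hat O(k^2)$ time.

*Proof.* Let $t_j=b^j$, and let $J$ be least with $t_J>k$. Then $t_J\le bk\le k^2$. We construct maps $E_j$ with expected expansion at most $\alpha_j$, whose decoders find optimal scripts for distances $0<d<t_j$ with probability at least $1-k^{-3}$. We then take $E=E_J$.

The map $E_0$ is empty, $\alpha_0=0$, and its decoder always fails.

**Construction.** The vector $E_j(x)$ is the concatenation of $3\log k$ independent trials. A trial draws its own marks, its own maps $R$ and $E_{j-1}$, and a fingerprint $h=h_{t_{j-1}}$ from Theorem 3. It splits $x$ into $t_j$-blocks $B_0,B_1,\dots$ and forms a set $S(x)$ of items of three tagged types.

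1. *Location items*, following [BZ]. For each dyadic interval $I\subseteq[0,2^L)$ containing a block index, one item holds $I$, the total length of its blocks, and a KR fingerprint of the list of its blocks.
2. *Recursive items.* For every block $i$ and coordinate $c$, include $(i,c,E_{j-1}(B_i)[c])$.
3. *Watermarked items*, following [KS]. For every block $i$, include $(i,h(B_i),u)$ for each record $u\in R(B_i)$ and for each of $t_j$ fixed dummy values $u$.

The trial outputs the table $Z(S(x))$, with a capacity $s_j$ chosen below.

**Expansion.** Fix marks for which $x$ and $y$ have equally many blocks, all satisfying Lemma 10(b). A pair of blocks at distance $d\ge1$ contributes the following to $\mathbb E|S(x)\triangle S(y)|$:

- $O(\log n)$ location items;
- at most $2\alpha_{j-1}d$ recursive items;
- $O(d\log^2n)+(\gamma d/t_{j-1})\cdot\tilde O(t_j)$ watermarked items, by Lemma 11 and Theorem 3.

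The total is at most $a_jd$, where $a_j=2\alpha_{j-1}+\tilde O(\gamma b)$. Set $s_j=\lceil100a_jt_j\rceil$.

Consider a single edit. If the event of Lemma 10(c) holds, with $T=y$, the tables differ in $O(a_j\log s_j)$ entries in expectation. The event fails with probability $O(1/t_j)$, and the whole table has only $O(a_jt_j\log s_j)$ entries. So we may take $\alpha_j=O(a_j\log s_j\log k)$.

Since $\log n\le k$, induction gives $s_j\le k^{O(1)}$ and
$$\alpha_j=O(\log^2k)\,\big(\alpha_{j-1}+\tilde O(\gamma b)\big).$$
The factor multiplied at each level is polylogarithmic in $k$, not in $n$. Therefore $\alpha_J=\hat O(1)$ and $M=O(\alpha_Jt_J)=\hat O(k)$. Entries gain $O(\log n)$ bits per level. The seed consists of $(\log k)^{O(J)}$ seeds of $\hat O(1)$ bits.

**Decoding.** In each trial, recover the differing items by Lemma 12. The location items show whether the numbers of blocks agree; if they do not, the trial fails.

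The location items also identify the differing blocks. Every dyadic ancestor of a differing block differs too, so its length in both strings is recovered. The starting position of the block is the sum, over its ancestors that are right children (itself included), of the parent's length minus the child's length.

For each differing pair of blocks, do the following.

- If its dummy items were recovered, the fingerprints differ, so *all* records of both blocks were recovered. Build both blocks by (T3), and run (T4) with threshold $t_j$.
- Otherwise, read the difference of the two $E_{j-1}$ vectors from the recursive items, and decode it recursively.

Concatenate the scripts. The trial fails if any step fails or the total length reaches $t_j$. Return the shortest script found by any trial.

An invalid script can arise only from a negligible event in (T2), Lemma 11 or Lemma 12. There are polynomially many such events over all levels.

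Now let $\mathrm{ed}(x,y)<t_j$. In a given trial, each of the following has probability at most $0.01$, up to negligible terms:

- the event of Lemma 10(c) fails;
- it holds but $|S(x)\triangle S(y)|>s_j$ (by Markov's inequality);
- the difference fits but the table decoder fails.

When the event of Lemma 10(c) holds, fewer than $k^2$ pairs of blocks differ. A pair at distance at least $t_{j-1}$ has different fingerprints, except with probability $k^{-4}$. A closer pair is solved optimally by either branch, except with probability $k^{-3}$.

So each trial returns an optimal script with probability at least $1/2$. All trials miss with probability at most $k^{-3}$.

**Resources.** Each trial keeps its table, its current block and $O(\log n)$ unfinished location items. When a block ends, we compute its fingerprint, records and recursive encoding from the compressed store, and add the items to the table. Apart from recursion, this takes $\hat O(k)$ space and $\hat O(k)$ time per symbol. The recursion multiplies these bounds by $(\log k)^{O(J)}$.

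In the decoder, a table returns no more items than it has nonzero input entries. Each nonzero entry passed to a recursive call comes from its own recovered items. So each level handles at most $M$ items in total. A call to (T4) at level $j$ costs $\tilde O(t_j^2)$ and is charged to its $t_j$ dummy items. The total time is $\hat O(Mt_J)=\hat O(k^2)$, and the space is $\hat O(k)$. ∎

**Proof of Theorem 2.** Use $O(\log n)$ independent copies of $E$. Return the shortest decoded script if its length is at most $k$. Otherwise report that the distance exceeds $k$. ∎

## 6. Proof of Theorem 1

We describe a *run* that outputs a value in $\{0,\dots,k+1\}$ at each text position, where $k+1$ means "more than $k$". It has two properties:

- Except with negligible probability, no output is too small.
- Each fixed output is correct with probability at least $0.9$.

The minimum over $O(\log n)$ independent runs is then correct everywhere with probability at least $1-1/n$.

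A run splits $P$ and $T$ into $k$-blocks, using the same marks. If it makes more than $n/k$ cuts, or a block violates Lemma 10(b), it stops and outputs $k+1$ from then on. This has probability at most $0.01$ plus a negligible term.

Write $P=P_0\cdots P_rP_*$, where $P_*$ is the tail. Let $T_0,T_1,\dots$ be the completed text blocks, and let $U$ be the current tail of the text. We keep $P_0$, $P_*$ and $U$ in the store (T3).

### Case 1: the pattern has a cut

For a block $B$, let $c(B)$ be the least distance between $P_0$ and a suffix of $B$, capped at $k+1$. Banded dynamic programming on the reversed strings computes it in $\tilde O(k|B|)$ time and $\tilde O(k)$ space.

Let $\mathrm{code}(B)$ be the vector $E(B)$, with each entry split into a fixed number of $O(\log n)$-bit digits, followed by the symbol $c(B)$. All codes have the same length $\hat O(k)$. By Proposition 13(a), for some $\alpha=\hat O(1)$,
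$$\mathbb E\,\mathrm{Ham}(\mathrm{code}(B),\mathrm{code}(B'))\le\alpha\,\mathrm{ed}(B,B').$$

Run (T5) with $\kappa=100\alpha k+1$ on
$$\text{pattern }\ \#\,\mathrm{code}(P_1)\cdots\mathrm{code}(P_r),\qquad\text{text }\ \mathrm{code}(T_0)\,\mathrm{code}(T_1)\cdots,$$
where $\#$ is a new symbol. Each code is fed in as soon as its block ends.

Suppose that an occurrence is reported at the end of $\mathrm{code}(T_j)$. The mismatch at $\#$ reveals $c(T_{j-r})$. The other mismatches reveal all nonzero vectors $E(P_i)-E(T_{j-r+i})$. Decode these vectors, and let $\sigma$ be $c(T_{j-r})$ plus the total length of the scripts. Set $\sigma=\infty$ if there is no occurrence, if a decoder fails, or if no text block has ended yet.

Until the next cut, output
$$\min\big(k+1,\ \sigma+\mathrm{ed}(P_*,U)\big).$$
The last distance, capped at $k+1$, is maintained by banded dynamic programming in $\tilde O(k)$ time per symbol.

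*Correctness.* Except with negligible probability, all decoded scripts are valid and distinct blocks have distinct encodings. Every output at most $k$ is then the cost of an actual alignment of $P$ with a suffix of the text. So no output is too small.

Now fix a text position $e$ whose best suffix $T[a,e)$ is at distance $d\le k$ from $P$. With probability at least $0.98$, the event of Lemma 10(c) holds. Then, for the last completed block $T_j$,
$$c(T_{j-r})+\sum_{i=1}^r\mathrm{ed}(P_i,T_{j-r+i})+\mathrm{ed}(P_*,U)=d.$$
By Markov's inequality, there are at most $\kappa$ mismatches with probability at least $0.99$. The at most $k$ unequal pairs are all decoded optimally with probability at least $1-k^{-2}$. Allowing for a stopped run, the output is $d$ with probability at least $0.9$.

*Resources.* Every component uses $\hat O(k)$ space. Computing the blocks and their codes takes $\hat O(nk)$ time. There are at most $n/k$ codes, so (T5) receives $\hat O(n)$ symbols.

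The charging argument in Proposition 13 bounds the decoding time by $\hat O(k)$ per nonzero input entry. Each reported occurrence therefore costs $\hat O(k\kappa)=\hat O(k^2)$. We examine at most $n/k$ occurrences, so the total time is $\hat O(nk)$.

### Case 2: the pattern has no cut

Here $P=P_*$ is stored in full. We output the least distance between $P$ and a suffix of $U$, capped at $k+1$. This is never too small. On the event of Lemma 10(c), the best suffix of the text contains no cut, so it lies in $U$ and the output is correct.

It remains to compute this value quickly. Let $m=|P|$, and let $D[i,e]$ be the least distance between $P[0,i)$ and a suffix of $U[0,e)$. Column 0 is given by $D[i,0]=i$. Whenever $|U|$ reaches a positive multiple $e_0$ of $k$, use (T3) and (T4) to compute the capped values $D[i,e_0]$ for $i\ge m-2k$. This takes $\tilde O(k^2)$ time and $\tilde O(k)$ space.

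For the next $k$ columns, run the ordinary recurrence on these rows only. A path of cost at most $k$ that ends at $(m,e)$ with $e\le e_0+k$ stays in these rows from column $e_0$ onward. So the capped values in row $m$ are exact. The amortized time is $\tilde O(k)$ per symbol. ∎

## 7. What remains open

We do not achieve $\tilde O(k)$ space, and our time bound is amortized. By [O], the factor $\Gamma^{O(1)}$ cannot be removed from Theorem 3. An $\tilde O(k)$-space algorithm therefore cannot come from improving that fingerprint. We do not know whether a superpolylogarithmic overhead is necessary for pattern matching or for exact sketching.
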